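\documentclass[leqno,12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{\indent\sc Theorem}[section]
\newtheorem{proposition}[theorem]{\indent\sc Proposition}
\newtheorem{lemma}[theorem]{\indent\sc Lemma}
\newtheorem{claim}[theorem]{\indent\sc Claim}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbf{C}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fE}{\mathfrak{E}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\fR}{\mathfrak{R}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\de}{\mathrm{d}}
\DeclareMathOperator{\Trop}{Trop}
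\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\td}{trdeg}

\title[Polynomial-exponential equations]{Polynomial-exponential equations -- projections of any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
\noindent Mantova and Masser proved Zilber's conjecture on exponential-algebraic closedness for varieties in $\CC^n\times\CC^{*n}$ whose projection to $\CC^n$ is a curve. We extend their theorem to projections of every dimension, under the weakest possible hypothesis involving the projection alone. We also answer their question on Zariski density for surfaces, and we prove the conjecture in full for $n=3$.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $\cV$ be a closed irreducible algebraic variety in $\CC^n\times\CC^{*n}$, with coordinates $(z,w)$. We look for \emph{exponential points} of $\cV$, that is, points
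\[ (z,e^z)=(z_1,\ldots,z_n,e^{z_1},\ldots,e^{z_n}). \]
For $m$ in $\ZZ^n$ write $m\cdot z$ for the corresponding linear form and $w^m$ for the corresponding monomial. One calls $\cV$ \emph{free} if neither of these is constant on $\cV$ when $m\neq0$. One calls it \emph{normal} (or rotund) if, for all linearly independent $m_1,\ldots,m_l$ in $\ZZ^n$, at least $l$ of the $2l$ functions $m_i\cdot z,\ w^{m_i}$ are algebraically independent on $\cV$. Zilber \cite{Zil} conjectured that every free and normal $\cV$ has an exponential point. By Bays and Kirby \cite{BK} this would imply that the complex exponential field is quasiminimal.

Let $\pi$ be the projection to $\CC^n$, let $\cX$ be the Zariski closure of $\pi(\cV)$, and put $d=\dim\cX$. Brownawell and Masser \cite{BM} settled the case $d=n$ (see also \cite{AKM,DFT}). Mantova and Masser \cite[Theorem 1.1]{MM} settled $d=1$, assuming only that $\dim\cV\geq n$ and that no $m\cdot z$ with $m\neq0$ is constant on $\cX$. This gave the conjecture for $n=2$, and they raised the problem of other values of $d$. For $1<d<n$ the main result so far is that of Gallinaro \cite{Gal}, which proves the conjecture for products $\cX\times\cW$ with $\cX$ a linear space. Accounts of the known cases can be found in \cite{AG} and in the introduction to \cite{Asl}.

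Here we treat every $d$, with $\cX$ not necessarily linear and $\cV$ not necessarily a product. Say that $\cX$ is \emph{non-degenerate} if $m_1\cdot z,\ldots,m_d\cdot z$ are algebraically independent on $\cX$ whenever $m_1,\ldots,m_d$ in $\ZZ^n$ are linearly independent.

\begin{theorem}\label{thm1}
Let $\cV$ have dimension at least $n$, and suppose that $\cX$ is non-degenerate. Then $\cV$ has exponential points, and their projections are Zariski dense in $\cX$.
\end{theorem}

For $d=1$ the hypothesis is exactly that of \cite{MM}, and for $d=n$ it is empty, as in \cite{BM}. Our proof uses neither result. For $d=n-1$ the hypothesis says that $\cX$ is not a cylinder in a rational direction.

No weaker condition on $\cX$ alone will do. Indeed, suppose that $m_1,\ldots,m_d$ are linearly independent but the $m_i\cdot z$ are algebraically dependent on $\cX$. Then the points $(e^{m_1\cdot z},\ldots,e^{m_d\cdot z})$, for $z$ in $\cX$, form a set of measure zero. Choose $b$ in $\CC^{*d}$ outside this set, and a component $\cW$ of the variety $w^{m_i}=b_i$ $(i=1,\ldots,d)$. Then $\cX\times\cW$ has dimension $n$ and no exponential point.

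One can say more by taking the fibres of $\pi$ into account. Let $K$ be an algebraic closure of $\CC(\cX)$, and let $\cW$ in $K^{*n}$ be the generic fibre of $\cV\to\cX$. Its tropical variety $\Trop\cW$, for the trivial valuation on $K$, is a finite union of rational cones in $\RR^n$ of dimension $\dim\cW$. Call a rational subspace $H$ of $\RR^n$ \emph{transverse} to $\cX$ if its complexification $H_\CC$ meets the tangent space $T_z\cX$ only in $0$ for general $z$ in $\cX$.

\begin{theorem}\label{thm2}
Let $\cV$ have dimension $n$, and suppose that $\Trop\cW$ lies in a finite union of rational subspaces transverse to $\cX$. Then the conclusion of Theorem~\ref{thm1} holds.
\end{theorem}

Mantova and Masser also asked whether the exponential points are dense in $\cV$ itself when $n=2$ and $d=1$. Under their hypotheses this can fail: on the surface
\begin{equation}\label{square}
z_1^2=2\pi i z_2,\qquad w_1=1
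\end{equation}
every exponential point has $w_2=1$. But this surface is not free, and there is no other obstruction.

\begin{theorem}\label{thm3}
The exponential points of a free irreducible surface $\cS$ in $\CC^2\times\CC^{*2}$ are Zariski dense in $\cS$.
\end{theorem}

Theorems~\ref{thm1} and~\ref{thm3}, with one further argument, give the conjecture in three variables.

\begin{theorem}\label{thm4}
Every free and normal irreducible variety in $\CC^3\times\CC^{*3}$ has an exponential point.
\end{theorem}

\subsection*{A proof sketch}
In \cite{MM} there is a single equation on a curve, and a function without zeroes is written as an exponential. For several equations we use a Nullstellensatz with growth conditions instead.

Consider $e^z=z$. If this had only finitely many solutions, there would be an identity
\begin{equation}\label{toy}
Q(z)=(e^z-z)h(z)
\end{equation}
with a polynomial $Q\neq0$ and with $h$ the Laplace transform of a compactly supported distribution on $\RR$. On distributions, $e^z$ acts by translation and $z$ by differentiation. By looking at the last interval $(j,j+1)$ that meets the support, we see that the support lies in $\ZZ$. So $h$ is in $\CC[z,e^z,e^{-z}]$, and \eqref{toy} is an algebraic identity. Substituting $z$ for $e^z$ gives $Q=0$.

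In general the absence of solutions leads to one identity like \eqref{toy} for each chart of a toric compactification of $\CC^{*n}$. This step uses Ax's Theorem and Skoda's division theorem. The intervals become the cells $c$ of a periodic decomposition of $\RR^n$, and each cell carries a line bundle on a model of $\cW$. Suppose that the forms $m\cdot z$ with $m$ parallel to $c$ have transcendence degree $a$ on $\cX$, and that the monomials $w^m$ have transcendence degree $b$ on $\cW$. Then $c$ contributes to a certain Koszul complex only in degrees at least $a+b-\dim c$. Our hypothesis makes this number non-negative. So nothing can cancel the class of the function $1$ in degree $0$, whereas the identities would make the complex exact.

\subsection*{Further remarks}
Several ingredients come from earlier work. Open mapping arguments based on Ax's Theorem were used for this conjecture by Kirby \cite{Kir} and Gallinaro \cite{Gal}, and tropical geometry is central in \cite{Gal}. Ideals generated by exponential polynomials in rings of transforms of distributions were studied by Berenstein and Yger \cite{BY}. Our cells and line bundles are modelled on those of Bondal \cite{Bon} for toric varieties (see also \cite{HHL}), and Lemma~\ref{gv} is a logarithmic relative of the generic vanishing theorem of Green and Lazarsfeld \cite{GL}.

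Concerning Theorem~\ref{thm3}, Noguchi \cite[Section 4]{Nog} obtains density results for ample divisors with constant coefficients by Nevanlinna theory. The recent preprint \cite{CZ} studies common zeroes of exponential polynomials in one variable, a problem which overlaps with ours when $\cX$ is parametrized by polynomials. Our use of differences for integer-valued functions is classical; see \cite{JTW} for the definable setting.

We do not prove the whole conjecture, and Theorem~\ref{thm2} does not include all the degenerate linear spaces of \cite{Gal}. We shall see in Section~\ref{examples} that for $n=4$ the conjecture already has arithmetic consequences which our methods do not reach.

\subsection*{Structure of the paper}
Section~\ref{prelim} collects the results that we quote. Section~\ref{cells} contains the cohomological argument. Theorems~\ref{thm1} and~\ref{thm2} are proved in Section~\ref{main}, Theorem~\ref{thm3} in Section~\ref{density}, and Theorem~\ref{thm4} in Section~\ref{three}. We end with examples in Section~\ref{examples}.

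\section{Preliminaries}\label{prelim}

We start with Ax's Theorem \cite[Theorem 3]{Ax}.

\begin{lemma}\label{ax}
Let $\xi_1,\ldots,\xi_l$ $(l\geq1)$ be germs of holomorphic functions of one variable, no non-trivial integer combination of which is constant. Then $\CC(\xi_1,\ldots,\xi_l,e^{\xi_1},\ldots,e^{\xi_l})$ has transcendence degree at least $l+1$ over $\CC$. In particular, if the $\xi_i$ are rational functions on a curve $\cC$, then the $e^{\xi_i}$ are algebraically independent over $\CC(\cC)$.
\end{lemma}

A complete unimodular fan $\Delta$ in $\RR^n$ defines a smooth complete toric variety $\TT_\Delta$. For a cone $\sigma$ of $\Delta$, let $\sigma^\vee$ be the set of $\lambda$ in $\RR^n$ with $\lambda\cdot v\geq0$ for all $v$ in $\sigma$. The monomials $w^m$ with $m$ in $\sigma^\vee\cap\ZZ^n$ span the coordinate ring of an affine chart $U_\sigma$. The closed orbit $O_\sigma$ of this chart is a torus whose characters are the $w^m$ with $m$ orthogonal to $\sigma$.

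\begin{lemma}\label{trop}
Let $\cW$ be a closed irreducible subvariety of $\mathbf{G}_{\rm m}^n$ over an algebraically closed field with the trivial valuation.
\begin{enumerate}
\item $\Trop\cW$ is a finite union of rational cones of dimension $\dim\cW$.
\item If $\mu$ is a homomorphism of tori, then the corresponding linear map sends $\Trop\cW$ onto the tropical variety of the closure of $\mu(\cW)$.
\item The closure of $\cW$ in $\TT_\Delta$ meets $O_\sigma$ if and only if $\Trop\cW$ meets the relative interior of $\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
See \cite[Chapter 3]{MS} for (1) and (2), and \cite[Lemma 2.2]{Tev} or \cite[Section 6.3]{MS} for (3).
\end{proof}

For a closed set $S$ in $\RR^n$, let $\fE(S)$ be the space of distributions on $\RR^n$ with compact support contained in $S$, and put $\fE=\fE(\RR^n)$. We identify $u$ in $\fE$ with the entire function $z\mapsto\langle u,e^{\lambda\cdot z}\rangle$, where $\lambda$ is the variable in $\RR^n$. Convolution then becomes multiplication, $e^{m\cdot z}$ acts as translation by $m$, and $z_j$ acts as $-\partial/\partial\lambda_j$. In particular each $\fE(S)$ is a module over
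\[ \fR=\CC[z_1,\ldots,z_n]=\fE(\{0\}). \]

\begin{lemma}\label{dist}
\textup{(1)} For compact convex polytopes $S_1,\ldots,S_r$ we have $\fE(S_1\cup\cdots\cup S_r)=\fE(S_1)+\cdots+\fE(S_r)$.

\textup{(2)} Let $S$ be a compact subset of an affine subspace $A$, and let $\fR_A$ be the subalgebra of $\fR$ generated by the $v\cdot z$ with $v$ parallel to $A$. Let $\fE_A(S)$ be the $\fR_A$-module of distributions on $A$ supported in $S$. Then the natural map $\fR\otimes_{\fR_A}\fE_A(S)\to\fE(S)$ is an isomorphism.
\end{lemma}

\begin{proof}
In (1), two points in the same component of the union are joined within it by a path whose length is at most a constant times their distance. So by \cite[Theorem 2.3.10]{Hor} and Hahn--Banach, a distribution supported on the union is a finite sum of derivatives of measures on the union. Now split each measure among the $S_i$. Part (2) expresses the unique expansion of a distribution supported in $A$ in transversal derivatives of distributions on $A$; see \cite[Theorem 2.3.5]{Hor}.
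\end{proof}

Next comes the Nullstellensatz. For $\sigma$ in $\Delta$ fix a finite set $G_\sigma$ generating the monoid $\sigma^\vee\cap\ZZ^n$, and put
\[ \Lambda_\sigma(z)=1+|z|^2+\sum_{m\in G_\sigma}|e^{m\cdot z}|^2. \]
By the Paley--Wiener--Schwartz Theorem \cite[Theorem 7.3.1]{Hor}, the ring $\fE(\sigma^\vee)$ consists of the entire functions that are $O(\Lambda_\sigma^N)$ for some $N$.

\begin{lemma}\label{division}
Let $g_1,\ldots,g_s$ be in $\fE(\sigma^\vee)$ and let $Q\neq0$ be in $\fR$. Suppose that
\[ |Q|^N\leq C\Lambda_\sigma^{N'}(|g_1|+\cdots+|g_s|) \]
on $\CC^n$, for some positive integers $C,N,N'$. Then a power of $Q$ lies in the ideal of $\fE(\sigma^\vee)$ generated by $g_1,\ldots,g_s$.
\end{lemma}

\begin{proof}
Put $q=\min(n,s-1)$. Skoda's Theorem \cite[Th\'eor\`eme 1]{Sko} states that if $\varphi$ is plurisubharmonic and $f$ is entire with $\int|f|^2|g|^{-4q-2}e^{-\varphi}<\infty$, then $f=\sum g_jh_j$ for entire $h_j$ with $\int|h|^2|g|^{-4q}e^{-\varphi}<\infty$. This applies to $f=Q^{N(2q+1)}$ and $\varphi=B\log\Lambda_\sigma$ with $B$ large. As $|g|$ is bounded by a constant times a power of $\Lambda_\sigma$, we get $\int|h|^2\Lambda_\sigma^{-B'}<\infty$ for some $B'$. On unit balls $\Lambda_\sigma$ varies by a bounded factor, so the mean value inequality gives $|h|^2=O(\Lambda_\sigma^{B'})$.
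\end{proof}

Finally we need a standard variant of the Kawamata--Viehweg Theorem.

\begin{lemma}\label{kv}
Let $Y$ be a smooth projective variety over an algebraically closed field of characteristic zero. Let $A$ be the pull-back of an ample divisor under a morphism whose image has dimension $b$. Let $D$ be an integral divisor such that $-D$ is numerically equivalent to $\epsilon A+B$, where $\epsilon>0$ is rational and $B$ is a $\QQ$-divisor with simple normal crossings and coefficients in $[0,1)$. Then $\HH^q(Y,\cO(D))=0$ for $q<b$.
\end{lemma}

\begin{proof}
For $b=\dim Y$ this is \cite[Theorem 9.1.18]{Laz}. If $0<b<\dim Y$, take a general hypersurface section $Y_1$ of large degree. By Serre duality and vanishing, $\HH^q(Y,\cO(D-Y_1))=0$ for $q<\dim Y$, so $\HH^q(Y,\cO(D))$ injects into $\HH^q(Y_1,\cO(D))$. The hypotheses hold on $Y_1$ with the same $b$, and we conclude by induction.
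\end{proof}

\section{Cells and cohomology}\label{cells}

Let $\cV$, $\cX$ and $K$ be as in Section~\ref{intro}, and let $\xi=(\xi_1,\ldots,\xi_n)$ in $K^n$ be given by the coordinate functions on $\cX$. In this section $\cW$ denotes one irreducible component of the generic fibre. For a subgroup $M$ of $\ZZ^n$ put
\[ a(M)=\td_\CC\CC(m\cdot\xi:m\in M),\qquad b(M)=\td_KK(w^m:m\in M), \]
the second field being taken inside $K(\cW)$. Fix a complete unimodular fan $\Delta$. For $\sigma$ in $\Delta$, let $\mathfrak{I}_\sigma$ be the ideal of $\fE(\sigma^\vee)$ generated by the functions $F(z,e^z)$, where $F$ is regular on $\CC^n\times U_\sigma$ and vanishes on $\cV$.

\begin{proposition}\label{proper}
Suppose that
\begin{equation}\label{rot}
a(M)+b(M)\geq\operatorname{rank}M\qquad\text{for all }M.
\end{equation}
Then there is $\sigma$ in $\Delta$ such that every polynomial in $\mathfrak{I}_\sigma\cap\fR$ vanishes on $\cX$.
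\end{proposition}

The proof occupies the rest of this section. By resolution of singularities there is a smooth projective model $Y$ of $\cW$ over $K$, with a morphism to $\TT_\Delta$, such that the preimage of the boundary is a divisor $E_1+\cdots+E_r$ with simple normal crossings. Put
\[ v_i=(\ord_{E_i}w_1,\ldots,\ord_{E_i}w_n),\qquad D_\lambda=\sum_{i=1}^r(\lambda\cdot v_i)E_i\quad(\lambda\in\RR^n). \]
For $m$ in $\ZZ^n$, the divisor $D_m$ is that of $w^m$.

Consider the hyperplanes $\lambda\cdot v=j$, where $j$ is an integer and $v$ is a non-zero $v_i$ or a standard basis vector. They partition $\RR^n$ into relatively open bounded rational polytopes, which we call \emph{cells}. One of the cells is $\{0\}$, and $\ZZ^n$ permutes the cells freely with finitely many orbits. Let $M_c$ be the group of integer vectors parallel to a cell $c$; its rank is $\dim c$. The integer part $\lfloor D_\lambda\rfloor$ is the same for all $\lambda$ in $c$, and we put
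\[ L_c=\cO_Y(\lfloor D_\lambda\rfloor), \]
regarded as a subsheaf of the constant sheaf $K(Y)$. We have
\begin{equation}\label{Lc}
L_{c+m}=w^{-m}L_c,\qquad L_c\subseteq L_{c'}\ \text{ if }c'\subseteq\bar c,
\end{equation}
the second because the integer part is upper semicontinuous. We also attach to $c$ the $\fR$-module
\[ \fE_c=\fE(\bar c)/\fE(\bar c\setminus c). \]
Each of these two objects satisfies a vanishing theorem.

\begin{lemma}\label{gv}
We have $\HH^q(Y,L_c)=0$ for $q<b(M_c)$.
\end{lemma}

\begin{proof}
Let $m_1,\ldots,m_l$ be a basis of $M_c$. Take a log resolution $\beta:Y'\to Y$ of $\sum E_i$ on which $(w^{m_1},\ldots,w^{m_l})$ is a morphism to $(\mathbf{P}^1)^l$. Its image has dimension $b(M_c)$, and the sum $A$ of the polar divisors of the $w^{m_j}$ is the pull-back of an ample divisor.

Put $D'_\lambda=\beta^*D_\lambda$. The coefficient in $D'_\lambda$ of a component of $A$ is a linear form in $\lambda$. This form is negative at some $m_j$, so it is not constant on $c$. Hence we can fix a rational $\lambda$ in $c$ for which none of these coefficients is an integer. For small rational $\epsilon>0$, the divisor
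\[ B=D'_\lambda-\lfloor D'_\lambda\rfloor-\epsilon A \]
then has simple normal crossings and coefficients in $[0,1)$. A multiple of $D'_\lambda$ is principal, so $-\lfloor D'_\lambda\rfloor$ is numerically equivalent to $\epsilon A+B$. By Lemma~\ref{kv} we get $\HH^q(Y',\cO(\lfloor D'_\lambda\rfloor))=0$ for $q<b(M_c)$.

Since $D_\lambda$ has simple normal crossings, the sheaf $\omega_{Y'}(-\lfloor D'_\lambda\rfloor)$ has direct image $\omega_Y(-\lfloor D_\lambda\rfloor)$ and no higher direct images \cite[Lemma 9.2.19 and Theorem 9.4.1]{Laz}. So these two sheaves have the same cohomology, and Serre duality on $Y'$ and on $Y$ finishes the proof.
\end{proof}

We regard $K$ as an $\fR$-module through $z_j\mapsto\xi_j$.

\begin{lemma}\label{tor}
We have $\Tor_i^\fR(K,\fE_c)=0$ for $i>\dim c-a(M_c)$.
\end{lemma}

\begin{proof}
Let $\fR_c$ be the polynomial ring generated by the $m\cdot z$ with $m$ in $M_c$. Then $\fR$ is free over $\fR_c$, and by Lemma~\ref{dist}(2) we have $\fE_c=\fR\otimes_{\fR_c}\fE'$ for some $\fR_c$-module $\fE'$. Therefore $\Tor_i^\fR(K,\fE_c)=\Tor_i^{\fR_c}(K,\fE')$.

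The kernel $\mathfrak{p}$ of $\fR_c\to K$ is a prime of height $h=\dim c-a(M_c)$. The localization of $\fR_c$ at $\mathfrak{p}$ is a regular local ring of dimension $h$, so its residue field has a flat resolution of length $h$ over $\fR_c$. As $K$ is a direct sum of copies of this residue field, the result follows.
\end{proof}

We now assemble the cells into one sheaf. Choose $\CC$-linear complements
\[ \fE(\bar c)=\fE(\bar c\setminus c)\oplus\fF_c, \]
compatibly with translation by $\ZZ^n$. For every closed union $S$ of cells we have
\begin{equation}\label{split}
\fE(S)=\bigoplus_{c\subseteq S}\fF_c.
\end{equation}
Indeed the $\fF_c$ span, by Lemma~\ref{dist}(1) and induction on the dimension. If there were a relation $\sum u_c=0$ with non-zero $u_c$ in $\fF_c$, we could take a cell $c$ of largest dimension occurring in it. The other terms vanish near each point of $c$, so $u_c$ would be supported in $\bar c\setminus c$, which is impossible.

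Let $c_0=\{0\},c_1,\ldots,c_s$ represent the cells modulo $\ZZ^n$, in order of non-decreasing dimension. Make $\fE$ an algebra over $\CC[w^{\pm1}]$ by $w^m\mapsto e^{m\cdot z}$, and form the commutative ring
\[ \mathfrak{A}=K(Y)\otimes_{\CC[w^{\pm1}]}\fE=\bigoplus_{j=0}^sK(Y)\otimes_\CC\fF_{c_j}. \]
The second equality comes from \eqref{split}. Inside the constant sheaf $\mathfrak{A}$ on $Y$ define
\begin{equation}\label{N}
\cN=\sum_cL_c\otimes\fE(\bar c)=\bigoplus_{j=0}^sL_{c_j}\otimes_\CC\fF_{c_j},
\end{equation}
where the two expressions agree by \eqref{Lc} and \eqref{split}. This is a sheaf of modules over $\cO_Y\otimes_\CC\fR$. Multiplication by an element of $\fR$ does not enlarge supports, so the partial sums $\cN_0\subseteq\cdots\subseteq\cN_s=\cN$ on the right of \eqref{N} are submodules, and
\begin{equation}\label{graded}
\cN_0=\cO_Y\otimes_\CC\fR,\qquad\cN_j/\cN_{j-1}\cong L_{c_j}\otimes_\CC\fE_{c_j}.
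\end{equation}

Write $\Kos(\cdot)$ for the Koszul complex, placed in degrees $-n,\ldots,0$, with respect to the elements
\[ t_i=1\otimes z_i-\xi_i\otimes1\qquad(i=1,\ldots,n) \]
of $K\otimes_\CC\fR$. It takes short exact sequences of modules to short exact sequences of complexes.

\begin{lemma}\label{nonexact}
If \eqref{rot} holds, then the complex of sheaves $\Kos(\cN)$ is not exact.
\end{lemma}

\begin{proof}
The complex $\Kos(K\otimes_\CC\fR)$ is a resolution of $K$ by free $\fR$-modules. So $\Kos(\cN_0)$ is a resolution of $\cO_Y$, and its hypercohomology in degree $0$ is $K$. For the same reason $\Kos(K\otimes_\CC\fE_c)$ has cohomology $\Tor_i^\fR(K,\fE_c)$ in degree $-i$. Now $\Kos(L_c\otimes_\CC\fE_c)$ is the tensor product of $L_c$ with this complex of $K$-vector spaces, so
\[ \mathbb{H}^{-1}\bigl(Y,\Kos(L_c\otimes_\CC\fE_c)\bigr)=\bigoplus_q\HH^q(Y,L_c)\otimes_K\Tor_{q+1}^\fR(K,\fE_c). \]
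By Lemmas~\ref{gv} and~\ref{tor}, a non-zero term requires
\[ b(M_c)\leq q\leq\dim c-a(M_c)-1, \]
and \eqref{rot} forbids this. From \eqref{graded} we deduce $\mathbb{H}^{-1}(Y,\Kos(\cN/\cN_0))=0$. Hence $K=\mathbb{H}^0(Y,\Kos(\cN_0))$ injects into $\mathbb{H}^0(Y,\Kos(\cN))$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{proper}]
Suppose that each $\mathfrak{I}_\sigma$ contains a polynomial $Q_\sigma$ with $Q_\sigma(\xi)\neq0$. Let $U$ be any non-empty open subset of $Y$ mapping into some $U_\sigma$. We shall show that $\Kos(\cN(U))$ is exact. Such sets form a basis for the topology, so this will contradict Lemma~\ref{nonexact}.

Let $\mathfrak{B}$ be the subring of $\mathfrak{A}$ generated by $\cO_Y(U)$ and $\fE(\sigma^\vee)$. We first check that $\cN(U)$ is a $\mathfrak{B}$-module. Take $f\neq0$ in $L_c(U)$, $u$ in $\fE(\bar c)$ and $u'$ in $\fE(\sigma^\vee)$. The closed set
\[ S=\{\lambda:\ \lambda\cdot v_i+\ord_{E_i}f\geq0\text{ for all }E_i\text{ meeting }U\} \]
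is the union of the cells $c'$ for which $f$ is in $L_{c'}(U)$. In particular it contains $\bar c$. If $E_i$ meets $U$ then $v_i$ lies in $\sigma$, because the $w^m$ with $m$ in $\sigma^\vee$ are regular on $U$. So $S+\sigma^\vee\subseteq S$, and $uu'$ lies in $\fE(S)$. By \eqref{split} it follows that $f\otimes uu'$ is in $\cN(U)$, as required.

Now let $F=\sum_mF_m(z)w^m$ be regular on $\CC^n\times U_\sigma$ and vanish on $\cV$. Modulo the ideal of $\mathfrak{B}$ generated by $t_1,\ldots,t_n$ we have
\[ 1\otimes F(z,e^z)=\sum_mw^m\otimes F_m(z)\equiv F(\xi,w)\otimes1=0. \]
Hence $Q_\sigma(\xi)\otimes1\equiv1\otimes Q_\sigma\equiv0$. But $Q_\sigma(\xi)$ is a non-zero element of $K$, so $t_1,\ldots,t_n$ generate the unit ideal of $\mathfrak{B}$. Their Koszul complex on any $\mathfrak{B}$-module is therefore exact.
\end{proof}

\section{Proof of Theorems~\ref{thm1} and~\ref{thm2}}\label{main}

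We first deduce Theorem~\ref{thm1} from Theorem~\ref{thm2}. Over $\CC(\cX)$, the generic fibre of $\cV$ contains a closed irreducible subvariety of dimension $n-d$. Replacing $\cV$ by the closure of this, we may assume $\dim\cV=n$ without changing $\cX$. By Lemma~\ref{trop}(1), $\Trop\cW$ lies in finitely many rational subspaces of dimension $n-d$. Non-degeneracy says that for every such subspace $H$ the map $\cX\to\CC^n/H_\CC$ is dominant. Its differential is then bijective at a general point, so $H$ is transverse to $\cX$.

From now on let $\cV$ be as in Theorem~\ref{thm2}, with $\Trop\cW$ contained in the union of transverse rational subspaces $H_1,\ldots,H_k$.

Let us check \eqref{rot} for any component of $\cW$. Its tropical variety has dimension $n-d$, while each $H_j$ has dimension at most $n-d$. So the tropical variety contains a non-empty open subset of some $H=H_j$ with $T_z\cX\oplus H_\CC=\CC^n$ for general $z$. A basis of a group $M$ of rank $l$ gives a surjection $\mu:\CC^n\to\CC^l$, and by Lemma~\ref{trop}
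\[ l\leq\dim\mu(T_z\cX)+\dim\mu(H_\CC)\leq a(M)+b(M). \]

Choose a complete unimodular fan $\Delta$ in which each $H_j$ is a union of cones; for example, refine the fan of a suitable arrangement of rational hyperplanes. Let $\overline\cV$ be the closure of $\cV$ in $\CC^n\times\TT_\Delta$. If $\overline\cV\cap(\CC^n\times O_\sigma)$ dominates $\cX$, then the closure of $\cW$ meets $O_\sigma$, and so $\sigma$ lies in some $H_j$ by Lemma~\ref{trop}(3). Hence there is a dense Zariski open set $\cX^\circ$ of smooth points of $\cX$ such that
\begin{equation}\label{transverse}
T_z\cX\cap\CC\sigma=0\quad\text{whenever $z\in\cX^\circ$ and $\overline\cV$ meets $\{z\}\times O_\sigma$.}
\end{equation}
Here $\CC\sigma$ is the complex span of $\sigma$; we write $\RR\sigma$ for the real span.

The group $\CC^n$ acts holomorphically on $\CC^n\times\TT_\Delta$ by
\[ \zeta*(z,w)=(z+\zeta,e^\zeta w). \]
It preserves each $\CC^n\times U_\sigma$ and each $\CC^n\times O_\sigma$, and the graph of the exponential is one of its orbits.

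\begin{claim}\label{isolated}
If $P=(z,w)$ is in $\overline\cV$ with $z$ in $\cX^\circ$, then $0$ is isolated in the set of $\zeta$ with $\zeta*P$ in $\overline\cV$.
\end{claim}

\begin{proof}
Otherwise there is a non-constant holomorphic germ $\zeta(s)$, with $\zeta(0)=0$, such that $\zeta(s)*P$ stays in $\overline\cV$. Let $O_\tau$ be the orbit containing $w$. Let $H$ be the smallest rational subspace that contains $\tau$ and for which $H_\CC$ contains the germ $\zeta(s)$. Put $l=\dim H-\dim\tau$. The Zariski closure $\mathcal{B}$ of the germ $\zeta(s)*P$ in $\CC^n\times O_\tau$ is irreducible, and
\[ \mathcal{B}\subseteq\overline\cV\cap\bigl((z+H_\CC)\times\exp(H_\CC)w\bigr). \]

We have $\dim\mathcal{B}\geq l+1$. This is clear if $l=0$. If $l>0$, take integer vectors $m_1,\ldots,m_l$ orthogonal to $\tau$ which are linearly independent as forms on $H$. By the minimality of $H$, no non-trivial integer combination of the $m_i\cdot\zeta(s)$ is constant. These functions and their exponentials are restrictions of regular functions on $\mathcal{B}$, so Lemma~\ref{ax} gives the inequality.

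Put $e=\dim(T_z\cX\cap H_\CC)$. The closure of $\pi(\mathcal{B})$ is an irreducible subvariety of $\cX\cap(z+H_\CC)$ through $z$, so its dimension is at most $e$. Hence the fibre of $\mathcal{B}$ over $z$ has a component $\mathcal{F}$, which we regard as lying in $O_\tau$, with $\dim\mathcal{F}\geq l+1-e$.

As $\mathcal{F}$ lies in $\exp(H_\CC)w$, its tropical variety lies in $H/\RR\tau$. The relative interiors of the images of the cones $\sigma\supseteq\tau$ partition $\RR^n/\RR\tau$, so one of them meets $\Trop\mathcal{F}$ in a set of dimension $\dim\mathcal{F}$. For this $\sigma$ we get
\[ \dim(\RR\sigma\cap H)\geq\dim\tau+\dim\mathcal{F}\geq\dim H+1-e. \]
Thus the subspaces $\CC\sigma\cap H_\CC$ and $T_z\cX\cap H_\CC$ of $H_\CC$ have a non-zero vector in common. On the other hand Lemma~\ref{trop}(3), applied in the toric variety $\overline{O_\tau}$, shows that the closure of $\mathcal{F}$ meets $O_\sigma$. This contradicts \eqref{transverse}.
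\end{proof}

Now suppose that Theorem~\ref{thm2} fails for $\cV$. Then there is $Q$ in $\fR$, not identically zero on $\cX$, which vanishes on $\cX\setminus\cX^\circ$ and at the projections of all exponential points of $\cV$. Fix $\sigma$ in $\Delta$, and let $F_1,\ldots,F_s$ generate the ideal of $\overline\cV$ in $\CC^n\times U_\sigma$.

\begin{claim}\label{loj}
There are positive integers $C,N,N'$ such that on $\CC^n$
\[ |Q(z)|^N\leq C\Lambda_\sigma(z)^{N'}\sum_{j=1}^s|F_j(z,e^z)|. \]
\end{claim}

\begin{proof}
Let $\Omega$ be the part of $\CC^n\times U_\sigma$ where $Q(z)\neq0$. On $\Omega$ the function
\[ \|(z,w)\|=1+|z|+|Q(z)|^{-1}+\sum_{m\in G_\sigma}|w^m| \]
has compact sublevel sets. Consider
\[ \mathcal{U}=\{\zeta*P:\ P\in\overline\cV\cap\Omega,\ |\zeta|<1\}. \]
By the choice of $Q$, the graph of the exponential does not meet $\overline\cV\cap\Omega$. Since the graph is an orbit, it does not meet $\mathcal{U}$ either.

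The map $(\zeta,P)\mapsto\zeta*P$ sends $\CC^n\times\overline\cV$, which has pure dimension $2n$, to the manifold $\CC^n\times\TT_\Delta$ of the same dimension. For $P$ in $\overline\cV\cap\Omega$, Claim~\ref{isolated} shows that $(0,P)$ is isolated in its fibre. So the map is finite near this point, and its local image is an analytic set of dimension $2n$. Thus $\mathcal{U}$ contains a neighbourhood of $\overline\cV\cap\Omega$.

For large $r$ define
\[ \rho(r)=\inf\Bigl\{\sum_j|F_j(P)|:\ P\in\Omega\setminus\mathcal{U},\ \|P\|\leq r\Bigr\}. \]
This is positive, by compactness and the previous paragraph. It is definable in the structure $\RR_{\rm an}$, because $\mathcal{U}$ involves the exponential only on a bounded set. That structure is polynomially bounded \cite{vdD}, meaning that every definable function of $r$ is $O(r^N)$ for some $N$ as $r\to\infty$. Applying this to $1/\rho$ gives a constant $C_1$ with
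\[ 1\leq C_1\|P\|^N\sum_j|F_j(P)|\qquad(P\in\Omega\setminus\mathcal{U}). \]
If $Q(z)\neq0$ we may take $P=(z,e^z)$. Then $|Q(z)|\,\|P\|$ is at most a constant times a power of $\Lambda_\sigma(z)$, and the claim follows.
\end{proof}

By Lemma~\ref{division} a power of $Q$ lies in $\mathfrak{I}_\sigma$. This holds for every $\sigma$, contrary to Proposition~\ref{proper}. Theorems~\ref{thm1} and~\ref{thm2} are proved.

\section{Proof of Theorem~\ref{thm3}}\label{density}

In this section and the next, $\cC$ is a smooth complete curve with a pair $z=(z_1,z_2)$ of rational functions, no non-trivial integer combination of which is constant. We call the poles of $z_1$ and $z_2$ \emph{punctures}. At a puncture we use a local parameter $1/x$, so that $x\to\infty$.

\begin{lemma}\label{sector}
Let $\Phi=\sum_mf_me^{m\cdot z}$ be a non-empty finite sum over distinct $m$ in $\ZZ^2$, with each $f_m\neq0$ in $\CC(\cC)$. At each puncture there are finitely many directions such that, in any closed sector avoiding them,
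\[ \log|\Phi|=\max_m\Re(m\cdot z)+O(\log|x|)\qquad(x\to\infty). \]
\end{lemma}

\begin{proof}
Group the terms according to the polar part $P(x)$ of $m\cdot z$. This gives $\Phi=\sum_Pg_Pe^P$ with each $g_P$ meromorphic at the puncture, and $g_P\neq0$ by Lemma~\ref{ax}. Exclude the directions in which the leading term of some non-zero difference $P-P'$ is purely imaginary. In a closed sector avoiding them, one term $g_Pe^P$ dominates all the others.
\end{proof}

Let $\cS$ be as in Theorem~\ref{thm3}. By freeness $d\geq1$. If $d=2$ then a set with dense projection is dense in $\cS$, and Theorem~\ref{thm1} applies. So let $d=1$, and suppose that the exponential points are not dense.

A fibre of $\pi$ contains at most one exponential point. Hence all but finitely many exponential points lie on a finite union of curves dominating $\cX$. Take for $\cC$ a smooth complete model of a sufficiently large finite cover of $\cX$. We may then assume that a component of the generic fibre of $\cS$ is defined by an absolutely irreducible Laurent polynomial $F=\sum f_mw^m$ over $\CC(\cC)$. We may also assume that the branches of our curves form a finite set $A$ of pairs $g=(g_1,g_2)$ of non-zero rational functions on $\cC$. So all but finitely many zeroes of $\Phi=\sum f_me^{m\cdot z}$ satisfy
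\begin{equation}\label{both}
e^{z_1}=g_1,\qquad e^{z_2}=g_2
\end{equation}
for some $g$ in $A$.

\subsection*{Case 1: the exponents of $F$ are not collinear}
Fix a puncture and write $z=\gamma x^p+O(|x|^{p-1})$, with $p\geq1$ and $\gamma\neq0$ in $\CC^2$. We count the zeroes of $\Phi$ in $r<|x|<2r$ in two ways.

The functions $r^{-p}\log|\Phi(rx)|$ are subharmonic and uniformly bounded above on $1<|x|<2$. By Lemma~\ref{sector} they converge almost everywhere to $\max_m\Re((m\cdot\gamma)x^p)$ as $r\to\infty$. So they also converge locally in $L^1$ (see \cite[Theorem 4.1.9]{Hor}). The numbers $m\cdot\gamma$ are not all equal, so the limit is not harmonic. Taking Laplacians, we find at least $\kappa r^p$ zeroes, counted with multiplicity, for some $\kappa>0$ and all large $r$.

These multiplicities are bounded. Indeed the Wronskian of the terms of $\Phi$ is not identically zero by Lemma~\ref{ax}. It is an exponential times a function meromorphic at the puncture, so it has no large zeroes. Therefore a large zero of $\Phi$ has multiplicity less than the number of terms.

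For a contradiction it now suffices to show that each system \eqref{both} has $o(r^p)$ solutions in the annulus. Its solutions satisfy $\Re z=O(\log|x|)$. So if $\gamma_1,\gamma_2$ are linearly independent over $\RR$, there are no large solutions. Otherwise, for any $\epsilon>0$ there is $m\neq0$ in $\ZZ^2$ with $|m\cdot\gamma|<\epsilon$. The function $e^{m\cdot z}-g^m$ is not identically zero by Lemma~\ref{ax}, and it is $O(\exp(\epsilon|x|^p))$. By Jensen's formula it has at most $C\epsilon r^p$ zeroes in the annulus for large $r$, where $C$ depends only on $p$. This finishes Case 1.

\subsection*{Case 2: the exponents of $F$ are collinear}
After a change of coordinates in ${\rm GL}_2(\ZZ)$ we may take $F=w_1-f$. Here $f$ is not constant, because $\cS$ is free. Choose a pole of $z_1$, of order $p$ say, and choose $x$ with $z_1=2\pi ix^p$. Regard
\[ \phi=\frac{z_1-\log f}{2\pi i},\qquad\psi_g=\frac{z_2-\log g_2}{2\pi i}\quad(g\in A) \]
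as functions of $s=x^p$ on a half-plane $\Re s>s_0$, with fixed branches. We have $\phi=s+O(\log|s|)$ and $\de\phi/\de s\to1$. So for $s_0$ large $\phi$ is injective, and its image contains all large $t$ with $|\arg t|<1$. We use $t=\phi$ as the variable on this sector.

Each $\psi_g(t)$ has polynomial growth there. By Cauchy's estimates there is $N\geq1$ such that every $\psi_g^{(N)}(t)$ tends to $0$ along the real axis. Every large integer $t$ gives a zero of $\Phi$, so by \eqref{both} some $\psi_g(t)$ is an integer. Among any $N|A|+1$ consecutive large integers, at least $N+1$ belong to the same $g$. Hence one function $\psi=\psi_g$ takes integer values on infinitely many sets of $N+1$ integers of bounded diameter.

The $N$th divided differences of $\psi$ on these sets are rational numbers with bounded denominators. They tend to $0$, so eventually they vanish. By Rolle's Theorem the real and imaginary parts of $\psi^{(N)}$ both have arbitrarily large real zeroes. They are definable in the structure $\RR_{\rm an,exp}$, which is o-minimal \cite{DM}, so their zero sets are finite unions of points and intervals. Therefore they vanish for all large $t$. Thus $\psi=P(\phi)$ for a polynomial $P$. Its coefficients are rational, because it takes integer values at infinitely many integers.

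Now $P'(\phi)=\de\psi/\de\phi$ lies in $\CC(\cC)$. But $\phi$ is transcendental over $\CC(\cC)$, by Lemma~\ref{ax} applied to $\log f$. So $P'$ is a rational constant $\alpha$, and
\[ \de(z_2-\alpha z_1)=\frac{\de g_2}{g_2}-\alpha\frac{\de f}{f} \]
on $\cC$. The right-hand side has at most simple poles, so $z_2-\alpha z_1$ has no poles and is constant. This contradicts freeness, and Theorem~\ref{thm3} is proved.

\section{Proof of Theorem~\ref{thm4}}\label{three}

Normality gives $\dim\cV\geq3$, and freeness gives $d\geq1$. If $d=1$ or $d=3$ then $\cX$ is non-degenerate. By Theorem~\ref{thm1} we may therefore assume that $\cX$ is a degenerate surface. After a change of coordinates in ${\rm GL}_3(\ZZ)$ we have $\cX=\cX'\times\CC$ for a plane curve $\cX'$. Let $\cC$ be the smooth complete model of $\cX'$.

Let $\cV'$ be the closure of the image of $\cV$ under $(z_1,z_2,w_1,w_2)$. It is free, it lies in $\cX'\times\CC^{*2}$, and by normality its dimension is $2$ or $3$. Its exponential points are Zariski dense, by Theorem~\ref{thm3} in the first case and by Lemma~\ref{ax} in the second.

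\subsection*{Case 1: $\dim\cV>\dim\cV'$}
By density some exponential point of $\cV'$ lies in the image of $\cV$. The fibre above it is closed and of positive dimension in $\CC\times\CC^*$. So this fibre has an exponential point, by Theorem~\ref{thm1} for $n=1$, where non-degeneracy is automatic. This gives an exponential point of $\cV$.

\subsection*{Case 2: $\dim\cV=\dim\cV'$}
Now $\cV'=\cX'\times\CC^{*2}$. There is a regular function $G\neq0$ on $\cV'$ such that $\cV\to\cV'$ is a finite unramified covering where $G\neq0$. The characteristic polynomials of $z_3$, $w_3$ and $1/w_3$ for this covering have coefficients in $\CC[\cV'][1/G]$. Since $z_3$ is transcendental over $\CC(\cC)$, some coefficient of its characteristic polynomial is not in $\CC(\cC)$.

Substitute $w_1=e^{z_1}$, $w_2=e^{z_2}$ in $G$ and in this coefficient. We obtain functions $\Phi$ and $\Psi$ on $\cC$ minus the punctures. By Lemma~\ref{ax}, $\Phi$ is not identically zero and the meromorphic function $\Psi$ is not rational. We suppose that $\cV$ has no exponential point, and show that $\Psi$ must then be rational.

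Away from the zeroes of $\Phi$, the covering gives local holomorphic branches $(f,g)$ of $(z_3,w_3)$, with $g\neq0$ and $e^f\neq g$ everywhere. Up to sign, $\Psi$ is an elementary symmetric function of the branches $f$. At a zero of $\Phi$ the branches are meromorphic in a root of the local parameter. If $f$ had a pole there, then $e^f/g$ would have an essential singularity and omit $0,1,\infty$ nearby, contrary to Picard's Theorem. So $\Psi$ is holomorphic away from the punctures.

Fix a puncture, with $z=O(|x|^p)$ there. By Jensen's formula the mean of $|\log|\Phi||$ on $|x|=r$ is $O(r^p)$. As $\Phi^k\Psi=O(\exp(C|x|^p))$ for some $k$ and $C$, the mean of $\log^+|\Psi|$ is $O(r^p)$ too. Subharmonicity now gives
\begin{equation}\label{order}
\log^+|\Psi(x)|=O(|x|^p).
\end{equation}

Take a ray whose direction is not one of those excluded for $\Phi$ in Lemma~\ref{sector}. Far out in a small sector around it we have $\log|\Phi|=O(|x|^p)$. So the branches $f$ and $\log g$ are single-valued there, and the characteristic polynomials give $\log|g|=O(|x|^p)$. The gradient estimate for harmonic functions then yields $\log g=O(|x|^p)$ on the ray.

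The function $\phi=f-\log g$ omits $2\pi i\ZZ$. For a large $x_0$ on the ray let $l$ be the least integer exceeding $|\phi(x_0)|$. Then $s\mapsto\phi(sx_0)/(2\pi il)$ omits $0$ and $1$ on a fixed simply connected neighbourhood of $[1,2]$, and has modulus at most $1$ at $s=1$. By Schottky's Theorem it is bounded on $[1,2]$ independently of $x_0$. That is,
\[ |\phi(sx_0)|\leq C(1+|\phi(x_0)|)\qquad(1\leq s\leq2). \]
By iteration $\phi$ has polynomial growth on the ray. Hence so does each $f$, and so does $\Psi$.

Choose finitely many such rays, with all gaps between consecutive ones smaller than $\pi/p$. By \eqref{order} and the Phragm\'en--Lindel\"of principle, $\Psi$ has polynomial growth near the puncture. Thus $\Psi$ is meromorphic on all of $\cC$, and so it is rational. This contradiction proves Theorem~\ref{thm4}.

\section{Examples}\label{examples}

\subsection*{Non-degenerate projections}
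As a first instance of $d=2$, Mantova and Masser \cite{MM} put forward the system
\[ e^x+e^{x^2-y^2}=x,\qquad e^y+e^{x^2-y^2}=-y. \]
Here $\cX$ is the surface $z_3=z_1^2-z_2^2$, which is not a cylinder. So by Theorem~\ref{thm1} the solutions $(x,y)$ are Zariski dense in $\CC^2$.

If $\cX$ is parametrized by $d$ variables, and the maximal minors of the Jacobian matrix are linearly independent over $\QQ$, then $\cX$ is non-degenerate by the Cauchy--Binet formula. For $(x,y,xy,x^3+y^3)$ the minors are $1$, $x$, $3y^2$, $-y$, $-3x^2$ and $3y^3-3x^3$. So we get a dense set of solutions of, for example,
\[ e^x+e^y+e^{xy}=x,\qquad e^x+e^{x^3+y^3}=y. \]

\subsection*{Degenerate projections}
The surface parametrized by $(x,y,1/x,1/y)$ is degenerate, but Theorem~\ref{thm2} applies to
\[ e^{x+2y}+e^{2x+y}=1,\qquad e^{1/x}+e^{1/y}=1. \]
Here $\cW$ is a product of two curves, and $\Trop\cW$ consists of nine cones, given by the pairs of edges of the two Newton triangles. Their spans are transverse to $\cX$, because each of $x+2y$, $2x+y$, $x-y$ is algebraically independent of each of $1/x$, $1/y$, $1/x-1/y$.

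Theorem~\ref{thm2} becomes false if a single cone is exempted from the hypothesis. Adjoin $w_3=w_2-1$ to \eqref{square}, leaving $z_3$ unrestricted. The resulting threefold has no exponential point. Its $\Trop\cW$ consists of the rays through $(0,1,0)$, $(0,-1,-1)$ and $(0,0,1)$, and only the last fails to be transverse.

\subsection*{Four variables}
For a polynomial $Q\neq0$ in one variable, the equations
\begin{gather*}
z_1=2ix,\qquad z_2=x^2,\qquad z_3=2\pi iw_2,\\
(1-ix)w_1=1+ix,\qquad w_4=Q(x)(w_3-1)
\end{gather*}
define, after eliminating $x$, a free and normal fourfold in $\CC^4\times\CC^{*4}$. It has an exponential point exactly when some root of $\tan x=x$ has $Q(x)\neq0$ and $e^{x^2}$ not an integer. So the conjecture for $n=4$ implies that $e^{x^2}$ is not an integer for infinitely many of these roots. The method of differences in Section~\ref{density} needs polynomial growth, and we do not know how to prove this statement.

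\end{document}
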